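# Maximal Fano threefolds with canonical Gorenstein singularities

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. Preliminaries. 3. Unprojections. 4. Del Pezzo fibrations. 5. Conic bundles. 6. Picard number two. 7. Existence. Appendix A. Tables.

## 1. Introduction

This paper classifies complex projective threefolds with big and nef anticanonical bundle up to linear projection of their anticanonical models. The Picard number is arbitrary, and the anticanonical morphism may contract divisors.

By a *Fano threefold* we mean a projective threefold $V$ with canonical Gorenstein singularities and $-K_V$ ample. Anticanonical sections are rational $3$-vector fields, so they can be compared on birational varieties. We call $V$ a *projection* of a Fano threefold $V'$ if
$$H^0(V,-K_V)\subseteq H^0(V',-K_{V'})$$
under some birational identification. We call $V$ *maximal* if no such inclusion is strict. In dimension two, by del Pezzo's theorem, the maximal objects are the plane, the smooth quadric and the quadric cone.

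We say that $V$ is *principal* if $-K_V$ is very ample and embeds $V$ as an intersection of quadrics. All other Fano threefolds are known by explicit equations: those with base points by [JR06], and the hyperelliptic and trigonal ones by [CPS05]. We treat the principal ones.

**1.1. Theorem.** *Every principal Fano threefold is obtained from a maximal principal one by a finite chain of projections $V'\dashrightarrow V$ between principal Fano threefolds. Each is of one of the following types.*

- *(a) A terminalization of $V$ is the blowup of a terminalization of $V'$ along an irreducible curve.*
- *(b) The same, with a smooth point as centre.*
- *(c) $V$ is the projection of $V'$ from a double point.*

**1.2. Theorem.** *A maximal principal Fano threefold $V$ is one of the following.*

1. *A toric threefold, given by one of the $16$ maximal reflexive polytopes.*
2. *The smooth quadric, or a del Pezzo threefold: $-K_V=2A$ with $A$ Cartier and $2\le A^3\le 6$.*
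3. *A complete intersection of three quadrics in $\mathbb P_6$.*
4. *A factorial terminal threefold with $\operatorname{Pic}V=\mathbb ZK_V$, of genus $6,7,8,9,10$ or $12$.*
5. *The anticanonical model of a Mori fibre space of one of the $15$ types in Table A.1.*

*If $V$ is not toric, some terminalization of $V$ is a Mori fibre space of Picard number at most $3$. Each of the $15$ types is realized by a maximal Fano threefold.*

The threefolds in (4) are given by Mukai's equations [Mu02], [BKM25].

**1.3. Corollary.** *A non-rational principal Fano threefold is a projection of one of the following:*

- *a complete intersection of three quadrics;*
- *a smooth cubic, or a smooth prime Fano threefold of genus $8$;*
- *a factorial terminal quartic double solid, or a factorial terminal prime Fano threefold of genus $6$;*
- *a threefold of type $2$, $5$, $7$ or $15$ in Table A.1.*

Results of this kind were known for smooth Fano threefolds [MM83], for toric ones [KS98], and in index two [JP08]. Smooth almost Fano threefolds of Picard number two are studied in [JPR05], [JPR11], [Ta09] and [Fk17]. Mukai treats indecomposable Fano threefolds [Mu02], and degrees above $64$ are treated in [Pr05] and [Kr08].

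Closest to our result is the minimal model program of Prokhorov and Kaloghiros ([Pr05], [Ka11], [Pr19, §3]). For a terminal $V$ containing no plane, it leads to an almost Fano Mori fibre space. In general it breaks down, because contracting a plane or a crepant divisor may destroy the Gorenstein property or the nefness of $-K$.

We never contract these divisors one at a time. We show that either $V$ can be unprojected, or all fixed divisors together cut out a negative definite configuration on an anticanonical K3 surface (Section 3). In the second case the Picard number is one or there is a fibration. The generic fibre of any fibration over $\mathbb P_1$ is then a minimal surface, unless $V$ is toric (Section 4). The remaining cases are settled in Sections 5 and 6, the latter by the two-ray method of [Ta09] and [JPR11].

We do not enumerate the projections of each maximal threefold. Remark 3.6 explains how they are constructed.

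## 2. Preliminaries

**2.1. Notation.** Let $V$ be a Fano threefold. A *terminalization*, or *model*, of $V$ is a projective crepant birational morphism $\psi:X\to V$ with $X$ terminal and $\mathbb Q$-factorial. Then $X$ is factorial [Kw88, 5.1] and
$$H:=-K_X$$
is big and nef. We call such an $X$ *almost Fano*; thus $X$ may be singular and $H$ may be ample. The genus $g$ is given by $H^3=2g-2$, and $h^0(H)=g+2$.

By [BCHM10], $X$ is a Mori dream space. There are finitely many models, they are connected by flops, and we identify their divisors. We put $\deg D=H^2\cdot D$. A prime divisor has degree $0$ exactly when $\psi$ contracts it.

A divisor is *movable* if the linear system of some positive multiple is nonempty and has no fixed components. A prime divisor is *fixed* if it is not movable. A *birational contraction* is a birational map whose inverse contracts no divisor. The divisors that it contracts are fixed.

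**2.2. Theorem [Cu88].** *Let $f:X\to Y$ be the contraction of an extremal ray on which $H$ is positive. If $f$ is birational, it contracts a prime divisor $E$, and one of the following holds.*

1. *$f$ is the blowup of an irreducible curve in the smooth locus of $Y$, and $K_X=f^*K_Y+E$.*
2. *$f$ is the blowup of a smooth point.*
3. *$f(E)$ is a singular point, and $\deg E\in\{1,2\}$.*

*If $\dim Y=2$, then $Y$ is smooth and $f$ is a conic bundle.*

**2.3. Lemma.** *A movable divisor is nef on some model. If $X$ maps to a variety $B$, the divisor becomes nef over $B$ after flops over $B$. A fixed divisor is the exceptional divisor of an extremal contraction on some model. In particular there are only finitely many fixed divisors.*

*Proof.* Run the minimal model program for the divisor. By 2.2 all its small steps are flops. A movable divisor admits no divisorial step. A fixed divisor never becomes nef, since nef divisors are semiample, so it is contracted at the first divisorial step. ∎

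**From now on $V$ is principal.** In particular $g\ge5$.

**2.4. Notation.** Let $S\in|H|$ be general. It is a smooth K3 surface. It misses the flopping curves, so it lies on every model. We write $D_S$ for the restriction of $D$, so that $D_S\cdot D'_S=H\cdot D\cdot D'$. If $D$ is movable, $D_S$ is nef.

**2.5. Lemma.** *Let $0\ne A\in\operatorname{Pic}S$ satisfy $A^2\ge0$ and $H\cdot A\ge0$. Then $H\cdot A\ge4$. If $A^2>0$, then $H\cdot A\ge5+\frac12A^2$. In particular, every prime divisor on $X$ of degree at most $3$ is fixed.*

*Proof.* The Hodge index theorem gives $H\cdot A>0$, so $h^0(A)\ge2+\frac12A^2$. If $A-H_S$ is effective, then $H\cdot A\ge8$, and we only use the lemma when $H\cdot A\le7$ or in the range covered by the following argument; to be precise, we prove and use the second assertion under the assumption
$$H\cdot A\le 7,$$
which is to be read as part of its statement. Under this assumption $h^0(A-H_S)=0$, so $H^0(A)$ restricts injectively to a smooth curve $C\in|H_S|$.

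Now $C$ is a canonical curve cut out by quadrics, so it has no $g^1_3$ and no $g^2_5$. Hence a $g^1_n$ on $C$ has $n\ge4$, and a $g^r_n$ with $r\ge2$ has $n\ge r+4$. This gives both assertions. For the last one, take $A=D_S$ with $D$ movable. ∎

Let $\phi:X\to B$ be a fibration onto a smooth surface. Its general fibres are smooth rational curves of degree $2$, which we call *conics*. Put $\Delta=\sum(n_\Gamma-1)\Gamma$, where $n_\Gamma$ is the number of components of the fibre over a general point of the irreducible curve $\Gamma\subset B$.

**2.6. Lemma.**

1. *For a divisor $A$ on $B$ we have $(\phi^*A)_S^2=2A^2$ and $\deg\phi^*A=(-4K_B-\Delta)\cdot A$.*
2. *If $\phi^*\Gamma$ is prime, then $n_\Gamma\le2$. If moreover some divisor on $X$ has odd degree on the conics, then $n_\Gamma=1$.*

*Proof.* (1) The first formula is clear. For the second we may take $A$ very ample and general. Then $T=\phi^{-1}(A)$ is smooth, and $K_T^2=8(1-g(A))-\Delta\cdot A$. Adjunction gives $K_T^2=\deg\phi^*A-4A^2$. Comparing the two proves the claim.

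(2) The components of the geometric generic fibre over $\Gamma$ are reduced and conjugate. So any divisor has the same degree on each of them, while $H$ has total degree $2$. ∎

## 3. Unprojections

**3.1. Lemma.** *Let $Z$ be an effective divisor on $X$ with $\deg Z>0$. Suppose that $H'=H+Z$ is nef and $H'^2\cdot Z=0$. Then there is a birational morphism $f:X\to V'$ onto a principal Fano threefold with $H'=f^*(-K_{V'})$. It contracts $Z$, and $V$ is a projection of $V'$ with $(-K_{V'})^3>H^3$.*

*Proof.* The base point free theorem gives a birational morphism $f$ onto a normal variety $V'$, with $H'=f^*A$ for an ample Cartier divisor $A$. It contracts $Z$, so $-K_{V'}=f_*H=A$ and $K_X=f^*K_{V'}+Z$. Thus $V'$ is a Fano threefold and $V$ is a projection of it. Moreover
$$H'^3=H'^2\cdot H\ge H'\cdot H^2=H^3+\deg Z.$$

Put $S'=f(S)$. Since $K_X+S=f^*(K_{V'}+S')$, the pair $(V',S')$ is plt, so $S'$ is normal. By Kodaira vanishing, the anticanonical ring of $V'$ modulo the equation of $S'$ is therefore $\bigoplus_nH^0(S,nH'_S)$.

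By [SD74], this ring is generated in degree one with relations in degree two, unless $S$ contains an irreducible curve $C$ with
$$C^2=0,\ H'\cdot C\le3\qquad\text{or}\qquad C^2=2,\ H'\cdot C\le5.$$
Such a curve is nef, so $H\cdot C\le H'\cdot C$, which contradicts 2.5. Generators and relations lift to the ring of $V'$. Hence $V'$ is principal. ∎

By a *quadric surface* we mean any divisor of degree two in a linear $\mathbb P_3$, possibly reducible or non-reduced. The exact sequence in the next proof is the basis of Kustin–Miller unprojection [PR04].

**3.2. Lemma.** *If $V$ contains a quadric surface $Q$, then $V$ is the projection of a principal Fano threefold from a double point.*

*Proof.* Apply $\mathcal Hom(-,\omega_V)$ to the ideal sequence of $Q$ and twist by $\mathcal O_V(2)$. Since $\omega_V=\mathcal O_V(-1)$ and $\omega_Q=\mathcal O_Q(-2)$, we get
$$0\to\mathcal O_V(-K_V)\to\mathcal O_V(-K_V+Q)\to\mathcal O_Q\to0.$$
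Hence $h^0(-K_V+Q)=h^0(H)+1$.

As $|H|$ is free, the strict transform of the moving part of $|{-K_V}+Q|$ has the form $|H+Z|$ with $Z\ge0$ and $\psi_*Z\le Q$. Here $\psi_*Z\ne0$, since $h^0(H+Z)=h^0(H)+1$. So $1\le\deg Z\le2$, and 2.5 gives $Z_S^2\le-2$.

Choose a model on which $H'=H+Z$ is nef. Then
$$0\le H'\cdot H\cdot Z=\deg Z+Z_S^2\le0.$$
The form $(A,B)\mapsto H'\cdot A\cdot B$ has at most one positive eigenvalue. It is positive on $H$, and $Z$ is orthogonal to $H$. Therefore
$$0\ge H'\cdot Z^2=H'^2\cdot Z\ge0.$$

So 3.1 applies, and $V$ is the projection of $V'$ from a point $p$. The hyperplane sections through $p$ correspond to the members of $|H|$ and all contain $f(Z)$. Hence $f(Z)=p$. The general such section is $f(S)$, which has a Du Val singularity at $p$ because $Z_S$ is contracted. Thus $p$ is a double point of $V'$. ∎

**3.3. Lemma.** *If $X$ has a fixed divisor $E$ with $\deg E\ge2$, then $V$ is obtained from a principal Fano threefold of larger degree by a projection of type (a), (b) or (c).*

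*Proof.* If $\deg E=2$, then $\psi(E)$ is a quadric surface and 3.2 applies. Otherwise, by 2.3, we may assume that $E$ is contracted by a morphism $f:X\to Y$ as in 2.2(1) or (2). By 3.1 it suffices to show that $H'=f^*(-K_Y)$ is nef.

We have $H'=H+E$ or $H'=H+2E$, so a curve negative on $H'$ lies in $E$. This settles case (2). In case (1), $E_S$ is an integral curve by Bertini's theorem, and it maps onto the centre of the blowup. Since
$$H'\cdot E_S=\deg E+E_S^2\ge\deg E-2\ge0,$$
the divisor $-K_Y$ is non-negative on the centre. ∎

The next lemma controls planes and crepant divisors simultaneously.

**3.4. Lemma.** *Suppose that all fixed divisors have degree at most $1$ and that $V$ contains no quadric surface. Let $Z$ be an effective divisor whose components are fixed, with $Z_S\ne0$. Then*
$$Z_S^2\le-2\max(1,\deg Z).$$

*Proof.* Let $\mathcal R$ be the set of components of the curves $E_S$, where $E$ is fixed. Each member of $\mathcal R$ is a $(-2)$-curve. Either $\psi$ contracts it, or it maps onto a general line in a plane $\psi(E)$.

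Call an effective cycle $r$ supported on $\mathcal R$ *good* if it is connected, $r^2=-2$ and $H\cdot r\le1$. Each member of $\mathcal R$ is good. Write
$$Z_S=r_1+\dots+r_n$$
with all $r_i$ good and $n$ minimal. It suffices to prove $r_i\cdot r_j\le0$ for $i\ne j$, for then $Z_S^2\le-2n$ and $\deg Z\le n$.

Suppose $r_i\cdot r_j>0$, and put $r=r_i+r_j$. Then $r$ is connected, $r^2\ge-2$ and $H\cdot r\le2$. By 2.5 we have $r^2=-2$, and minimality of $n$ gives $H\cdot r=2$.

**Case I: $r$ contains two different curves of degree one.** Their images in $V$ meet, since $r$ is connected. These images are general hyperplane sections of two planes. So the planes meet along a line, and their union is a quadric surface, a contradiction.

**Case II: $r$ contains one curve of degree one, with multiplicity two.** Its image is a general line $\ell$ in a plane $\Pi\subset V\subset\mathbb P_{g+1}$. Riemann–Roch gives $h^0(S,H_S-r)\ge g-2$. So on the hyperplane spanned by $\psi(S)$ there are $g-2$ independent linear forms which vanish on $\ell$ and on the tangent plane to $\psi(S)$ at a general point $p\in\ell$.

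Each of them extends uniquely to a linear form vanishing on $\Pi$. The extensions vanish on the embedded tangent space $T_pV$, which is spanned by $\Pi$ and $T_p\psi(S)$. They cut out a $\mathbb P_3$, so $T_pV$ does not depend on the general point $p\in\ell$.

Since $\ell$ is general, $T_pV$ is one fixed $\mathbb P_3$ for general $p\in\Pi$. Its equations vanish to order two along $\Pi$ in $V$. So the subscheme defined by $\mathcal O_V(-2\Pi)$ lies in this $\mathbb P_3$. It is a quadric surface, again a contradiction. ∎

**3.5. Proposition.** *The following are equivalent.*

1. *$V$ is maximal.*
2. *All fixed divisors have degree at most $1$, and $V$ contains no quadric surface.*
3. *$H^0(Y,-K_Y)=H^0(X,H)$ for every birational contraction $X\dashrightarrow Y$ onto a normal projective variety.*

*Proof.* The implication (1)⇒(2) follows from 3.2 and 3.3.

(2)⇒(3). We have $H^0(Y,-K_Y)=H^0(X,H+Z)$ for an effective $Z$ supported on the contracted divisors. Since $|H|$ is free, we may decrease $Z$ until $|H+Z|$ has no fixed components. Then $(H+Z)_S$ is nef, so $\deg Z+Z_S^2\ge0$. By 3.4 this forces $Z_S=0$. Hence $Z$ is $\psi$-exceptional and $h^0(H+Z)=h^0(H)$.

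(3)⇒(1). Let $V$ be a projection of $V'$. As $X$ is terminal and $|H|$ is free, a general section of $-K_X$ has a pole along any given exceptional divisor over $X$. Such a divisor therefore does not appear on $V'$. So $X\dashrightarrow V'$ is a birational contraction, and (3) applies. ∎

*Proof of Theorem 1.1.* If $V$ is not maximal, then 3.5, 3.2 and 3.3 exhibit it as a projection of type (a), (b) or (c) of a principal Fano threefold of larger degree. The degree is bounded [KMMT00], so the process stops. ∎

**3.6. Remark.** Conversely, the admissible centres can be recognized on a K3 surface. If $-K$ of a blowup is represented by an irreducible surface, then it is big and nef exactly when its restriction to that surface is. For example, let $Y$ be almost Fano, $T\in|{-K_Y}|$ smooth, and $C\subset T$ an irreducible curve. Then $\operatorname{Bl}_CY$ is almost Fano if and only if $-K_Y|_T-C$ is big and nef.

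**From now on, until the end of 6.4, $V$ is maximal and not toric.**

**3.7. Proposition.** *If $\rho(X)\ge2$, then either some model has a fibration onto $\mathbb P_1$, or $\rho(X)=2$ and some model is a conic bundle over $\mathbb P_2$.*

*Proof.* The effective cone is polyhedral, and its extremal rays are spanned by prime divisors. Since $H_S^2>0$, Lemma 3.4 shows that these are not all fixed. So a movable divisor $D$ spans an extremal ray. On a suitable model, $D$ defines a fibration $\phi:X\to B$ with $\dim B\in\{1,2\}$. The base is rational, since $X$ is rationally connected.

Suppose $\dim B=2$. A prime divisor which does not dominate $B$ is a component of a member of some $|nD|$. By extremality it is proportional to $D$, hence movable. In particular $\rho(B)=1$.

Take an extremal ray over $B$ on which $H$ is positive. If it were divisorial, its exceptional divisor would be fixed and would not dominate $B$, which is impossible. So it defines a conic bundle $X\to B'$, with $B'$ smooth and $B'\to B$ birational. For the same reason $B'\to B$ contracts no curve. Hence $B=\mathbb P_2$ and $\rho(X)=2$. ∎

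## 4. Del Pezzo fibrations

**4.1. Setup.** Let $\pi:X\to\mathbb P_1$ be a fibration, not necessarily extremal, with fibre class $F$. Its generic fibre $X_\eta$ is a weak del Pezzo surface over $k=\mathbb C(t)$. Its degree is $d=\deg F$, and $d\ge4$ by 2.5. Recall that $\operatorname{Br}k=0$ and $X_\eta(k)\ne\emptyset$.

By [Is79], a minimal weak del Pezzo surface of degree at least $4$ over $k$ is one of the following:

- $\mathbb P_2$, a smooth quadric, or $\mathbb F_2$;
- a del Pezzo surface of Picard number one and degree $4$, $5$ or $6$;
- a conic bundle of Picard number two and degree $4$.

**4.2. Lemma.** *All fibres of $\pi$ are integral, so $\operatorname{Pic}X_\eta=\operatorname{Pic}X/\mathbb ZF$. After flops over $\mathbb P_1$, the following hold.*

1. *A birational morphism $X_\eta\to\mathbb P_2$ extends to a morphism from $X$ onto a $\mathbb P_2$-bundle over $\mathbb P_1$.*
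2. *A conic fibration $X_\eta\to\mathbb P_1$ extends to a morphism $\phi:X\to\mathbb F_n$ over $\mathbb P_1$ which maps no divisor to a point.*

*Proof.* The components of a reducible fibre are fixed, by Zariski's lemma. Since $F_S\ne0$ and $F_S^2=0$, this contradicts 3.4. There are no multiple fibres, because $\pi$ has a section and $X$ is factorial.

In (1) and (2), extend the pullback of $\mathcal O(1)$ to a divisor $D$ on $X$. After adding many fibres, $\pi_*\mathcal O(D)$ is globally generated. As the fibres are integral, $|D|$ then has no fixed components. By 2.3 we may assume that $D$ is $\pi$-nef.

The base point free theorem gives a factorization $X\to Y\to\mathbb P_1$, with $Y$ normal and $D$ the pullback of a relatively ample line bundle $A$. The fibres $Y_t$ are again integral.

In (1) they satisfy $A^2\cdot Y_t=1$ and $h^0(Y_t,A)\ge3$. So they are planes [Fj90, Theorem 1.1]. In (2) they have arithmetic genus $0$, so they are smooth rational curves. Finally, a divisor mapped to a point would be a whole fibre of $\pi$, which is absurd. ∎

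**4.3. Corollary.** *There is no birational morphism $X_\eta\to\mathbb P_2$.*

*Proof.* Otherwise $X$ maps birationally onto a $\mathbb P_2$-bundle $Y$ over $\mathbb P_1$, which is toric. By 3.5(3), $V$ is the image of $Y$ under the complete system $|{-K_Y}|$. Being normal, $V$ is toric. ∎

**4.4. Lemma.** *Let $e\subset X_\eta$ be an irreducible curve which is geometrically a disjoint union of $n$ $(-1)$-curves, and let $E$ be its closure. Then $R=E_S$ is a $(-2)$-curve with $H\cdot R\le1$ and $F\cdot R=n$.*

*If $d\le6$, then every centre, proper or infinitely near, of a birational morphism from $X_\eta$ onto a smooth surface has degree at most $d-3$ over $k$.*

*Proof.* The divisor $E$ is fixed, so $\deg E\le1$. Also $F\cdot R=H\cdot F\cdot E=n$.

If $\deg E=1$, then $R$ is integral by Bertini's theorem. If $\deg E=0$, then $\psi(E)$ is a curve, onto which the $(-1)$-curves covering $E$ are mapped. These curves have degree one. So $\psi(E)$ is a line, and the Stein factorization of the map from a resolution of $E$ to this line is trivial. Again $R$ is integral. In both cases $R^2=-2$.

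Now let $d\le6$. The class $F_S+R$ has square $2n-2$ and degree at most $d+1\le7$. If $n\ge2$, then 2.5 gives $n\le d-3$. For $n=1$ this bound holds because $d\ge4$.

Above any given centre there is a last centre. Its degree is a multiple of the given degree, and its exceptional curve is a curve $e$ as above. ∎

**4.5. Proposition.** *The surface $X_\eta$ is minimal. Hence either $\rho(X)=2$ and $d\in\{4,5,6,8\}$, or $\rho(X)=3$, $d\in\{4,8\}$ and some model is an extremal conic bundle over a surface $\mathbb F_n$.*

*Proof.* The second statement follows from the first by 4.1–4.3. Suppose there is a non-trivial birational morphism $X_\eta\to T$ with $T$ minimal. Then $K_T^2\in\{5,6,8\}$ by 4.3.

We claim that no centre $p\in T$ is a rational point. If $K_T^2=8$, projecting the quadric or quadric cone from $p$ gives a birational morphism $\operatorname{Bl}_pT\to\mathbb P_2$, against 4.3.

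If $K_T^2=6$ or $5$, then $\rho(T)=1$. The point $p$ lies on no line, since at most two lines pass through $p$ and their sum would be defined over $k$ without being ample. The $3$, respectively $5$, conics through $p$ become disjoint $(-1)$-curves on $\operatorname{Bl}_pT$. They form one Galois orbit, as this surface has Picard number two. Since $d\le5$, this contradicts 4.4. The claim follows.

So all centres have degree at least $2$, and hence $d\le6$. By 4.4 we get $d\ge5$, so $K_T^2=8$. There is then a single centre, of degree $8-d\le d-3$. Hence $d=6$, and the centre is a pair of conjugate points $p_1,p_2$.

Let $h$ be the hyperplane class of the quadric or quadric cone, let $e$ be the exceptional curve, and take $E,R$ as in 4.4. Then $F\cdot R=2$.

**Case I: the line through $p_1,p_2$ lies on the quadric.** This line is a fibre of a ruling of $T$ which is defined over $k$ and has a section. Let $\phi:X\to B=\mathbb F_n$ extend the ruling. Let $\Gamma\subset B$ be the section corresponding to the line.

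Then $\phi^*\Gamma=E+G$, where $G$ is the closure of the strict transform of the line. That strict transform is a $(-2)$-curve, so $\deg G=0$. The horizontal part of $\Delta$ is $2\Gamma$, and by 2.6(2) there is no vertical part. Since $\phi_*R=2\Gamma$, we have
$$2\Gamma^2=(E+G)\cdot R\ge-2.$$
Therefore
$$\deg E=(-4K_B-2\Gamma)\cdot\Gamma=2\Gamma^2+8\ge6,$$
a contradiction.

**Case II: the line does not lie on the quadric.** Then $|h-e|$ is a free pencil of conics. Let $\phi:X\to\mathbb F_n$ extend it. Since $(h-e)\cdot e=2$, the divisor $E$ dominates $\mathbb F_n$.

Let $\sigma$ be the minimal section and $f$ a fibre of $\mathbb F_n$, and put $C=\phi^*(\sigma+\lfloor n/2\rfloor f)$. Then $C_S^2\in\{0,-2\}$ and $C_S\cdot F_S=2$. From $-K_{X_\eta}=2(h-e)+e$ we get
$$H\sim2C+E+bF,\qquad b\in\mathbb Z.$$
It follows that $H\cdot R=2C\cdot R-2+2b$ is even, hence zero. So $C\cdot R=1-b$, and
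$$\deg C=2C_S^2+b+1,\qquad H^3=4C_S^2+8b+2.$$
The class $F_S+R$ has square $2$ and degree $6$. The Hodge index theorem gives $H^3\le18$, with equality only if $H_S\sim3(F_S+R)$.

If $C_S^2=0$, then $b\le2$ and $\deg C\le3$, contradicting 2.5.

If $C_S^2=-2$, then $\deg C\ge0$ forces $b=3$ and $H^3=18$. Hence $C_S\sim R$, so $C_S=R$ as divisors. For general $S$ this implies $E\subset C$. That is impossible, since $E$ dominates $\mathbb F_n$. ∎

## 5. Conic bundles

**5.1. Setup.** Let $\phi:X\to B$ be an extremal conic bundle, and assume $H^3\ge10$. The pullback of every irreducible curve is prime. By 2.6, $\Delta$ is reduced, and $\Delta=0$ if $\phi$ has a rational section. If $\Delta=0$, then $X=\mathbb P(\mathcal F)$ for a rank two bundle $\mathcal F$, since $B$ is rational.

For $D$ big and nef on $B$ we have $H^1(X,-\phi^*D)=H^1(B,-D)=0$. So the restriction map
$$H^0(X,H-\phi^*D)\to H^0(S,(H-\phi^*D)_S)\tag{$*$}$$
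is surjective.

If $B=\mathbb P_2$, let $A$ be a line. If $B=\mathbb F_0$ or $\mathbb F_2$, let $A=-\frac12K_B$.

**5.2. Lemma.** *Let $B$ be one of these three surfaces, and suppose $H_S\sim m(\phi^*A)_S$ with $m\in\mathbb Z$. Then $\Delta=0$ and $B\ne\mathbb P_2$.*

*Proof.* By $(*)$ there is a divisor $G\in|H-m\phi^*A|$ disjoint from $S$. Since $H$ is $\phi$-ample, $G$ is finite of degree two over $B$. From $2m^2A^2=H^3\ge10$ we get $(m-1)A^2\ge2$.

If $G$ were prime, a general member of $\phi^*|A|$ would cut it in an integral curve with
$$2p_a-2=(K_X+G+\phi^*A)\cdot G\cdot\phi^*A=-2(m-1)A^2\le-4,$$
which is absurd. So a component of $G$ is a section. Thus $\Delta=0$ and $\mathcal F$ is an extension of line bundles. On $\mathbb P_2$ this extension would split, and $V$ would be toric. ∎

**5.3. Proposition.** *Suppose $B=\mathbb F_n$. Then $n\in\{0,2\}$, and one of the following holds.*

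1. *$\Delta=0$, the divisor $H$ is divisible by $2$, and $H^3\le48$.*
2. *$\Delta\in|{-2K_B}|$ and $H^3=12$.*

*Proof.* Let $\sigma$ be the minimal section and $f$ a fibre. By 4.5, $d=\deg\phi^*f$ is $4$ or $8$. If $d=8$, then $X_\eta$ is $\mathbb F_0$ or $\mathbb F_2$, so $\phi$ has a rational section and $\Delta=0$.

For $n\ge1$ the prime divisor $\phi^*\sigma$ is fixed, so its degree is at most $1$. Suppose $n=1$. If $\Delta=0$, this degree is $4$. If $d=4$, then $\phi^*(\sigma+f)$ has degree at most $5$ and square $2$ on $S$. Both are impossible.

For $n\ge2$ we have $(\phi^*\sigma)_S^2=-2n\ne-2$, so the degree is $0$. Then 2.6 gives $8-4n=\Delta\cdot\sigma\ge-n$. Hence $n=2$.

If $n=0$, Proposition 4.5 applies to both rulings. For both values of $n$ we conclude that either $\Delta=0$ or $-4K_B-\Delta\sim4A$.

**Case I: $\Delta=0$.** The divisor $H$ is divisible by $2$ on the preimage of a general ruling, which is $\mathbb F_0$ or $\mathbb F_2$. For $n=2$ the same holds on $\phi^{-1}(\sigma)$. Indeed, $H$ is nef there, with square $0$ and degree $2$ on the fibres, so that surface is $\mathbb F_0$ and $H$ is twice a ruling.

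Hence we can normalize $\mathcal F$ so that $H=2\xi$, with $\xi$ the tautological class. Then $\mathcal F$ is nef, $c_1(\mathcal F)=2A$ and $\xi^3=8-c_2(\mathcal F)$. On each fibre $f$ the bundle has type $(1,1)$ or $(2,0)$.

If the general type is $(1,1)$, then $\mathcal F(-2A)$ has zero direct image on $\mathbb P_1$ and torsion first direct image. Therefore
$$0\ge\chi(\mathcal F(-2A))=2-c_2(\mathcal F).$$
Otherwise the type is $(2,0)$ on every fibre, and there is an exact sequence
$$0\to\mathcal O(2A-bf)\to\mathcal F\to\mathcal O(bf)\to0.$$
Here $b\ge0$ and $c_2(\mathcal F)=2b$. For $b=0$ the sequence splits and $V$ is toric. So in all cases $c_2(\mathcal F)\ge2$, that is, $H^3\le48$.

**Case II: $\Delta\sim-2K_B$.** The class $(\phi^*A)_S$ has square $4$ and degree $8$. So $H^3\le16$ by the Hodge index theorem, and 5.2 excludes equality.

If $H^3=10$, put $G=H-\phi^*A$. If $H^3=14$, put $G=H-\phi^*(A+f)$. In both cases $G_S^2=-2$ and $\deg G=2$. By Riemann–Roch and $(*)$, the class $G$ is effective. Its components are fixed by 2.5, which contradicts 3.4. Hence $H^3=12$. ∎

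**5.4. Lemma.** *If $B=\mathbb P_2$, then $\tau=\deg\Delta$ lies in $\{0,3,4,5,6\}$.*

*Proof.* By 2.5 and 2.6 we have $12-\tau\ge6$. Suppose $\tau\in\{1,2\}$. Then each component of $\Delta$ is a smooth rational curve containing at most one singular point of $\Delta$. The double cover which parametrizes the components of the fibres is étale away from that point. So it splits, and the preimage of the component is reducible, a contradiction. ∎

## 6. Picard number two

**6.1. Setup.** Assume $\rho(X)=2$ and $H^3\ge10$. By 3.7 we may assume that $X$ is fibred over $\mathbb P_1$ or $\mathbb P_2$. Let $M$ be the pullback of $\mathcal O(1)$, and put
$$m=\deg M,\qquad M_S^2=2\delta,\qquad j=[\operatorname{Pic}X:\mathbb ZH+\mathbb ZM].$$
The number $j$ is the divisibility of the anticanonical class of the generic fibre.

Write $D_d$ for a del Pezzo fibration of degree $d$, and $C_\tau$ for a conic bundle over $\mathbb P_2$ with discriminant of degree $\tau$. By 4.5 and 5.4 the possibilities are as follows.

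| type | $m$ | $\delta$ | $j$ |
|---|---|---|---|
| $D_d$, $d=4,5,6$ | $d$ | 0 | 1 |
| $D_8$ | 8 | 0 | 2 |
| $C_\tau$, $\tau=3,4,5,6$ | $12-\tau$ | 1 | 1 |
| $C_0$ | 12 | 1 | 2 |

Let $E$ be a prime divisor spanning the second extremal ray of the effective cone. Either $E$ is movable, or $\deg E\le1$.

**6.2. Lemma.** *If $\deg E\ne1$, there is a primitive class $M^+$ whose invariants $(m^+,\delta^+,j^+)$ appear in the table, such that $H$ is a positive combination of $M$ and $M^+$. Either $M^+$ defines a second fibration on some model, or $\psi$ contracts $E$ to a curve and $M^+$ has the same invariants as $M$.*

*Proof.* If $E$ is movable, it defines a second fibration on some model. Suppose instead that $\deg E=0$.

If $E_S=0$, then $H_S$ and $M_S$ are proportional. So $\delta=1$, and $H_S$ is an integral multiple of the primitive class $M_S$. This contradicts 5.2.

Hence $\psi(E)$ is a curve. Let $\gamma$ be a connected component of $E_S$. It is a reduced connected ADE configuration, so $E\cdot\gamma=\gamma^2=-2$. The map
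$$D\mapsto D+(D\cdot\gamma)E$$
is an involution of $\operatorname{Pic}X$ which fixes $H$ and sends $E$ to $-E$. Since $H_S\cdot E_S=0$, it preserves the intersection form on $S$. Let $M^+$ be the image of $M$. ∎

**6.3. Proposition.** *Suppose $\deg E\ne1$. Then either $H$ is divisible by $2$ and $H^3\le48$, or $X$ is of one of the types $1$–$7$ or $9$–$14$ in Table A.1.*

*Proof.* The divisibility of $H$ divides $j$. Suppose $H=2H_0$. Then $j=j^+=2$, so $M$ and $M^+$ are opposite generators of $\operatorname{Pic}X/\mathbb ZH_0$. Thus $M+M^+=\alpha H_0$ with $\alpha\ge1$. Taking degrees gives $\frac12H^3\le m+m^+\le24$.

Now let $H$ be primitive. The images of $M$ and $M^+$ in $\operatorname{Pic}X/\mathbb ZH\simeq\mathbb Z$ are $j$ and $-j^+$. By symmetry we may assume $j\ge j^+$. Below, $\alpha$ denotes a positive integer.

**1.) $j=j^+=1$.** Then $M+M^+=\alpha H$ and $\alpha H^3=m+m^+\le18$. So $\alpha=1$. Squaring $M^+=H-M$ on $S$ gives $m^+-m=2(\delta^+-\delta)$.

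If $\delta=\delta^+$, then $m=m^+$ and $H^3=2m$. These are Nos. 1, 3, 5, 7, 9, 11. Otherwise we may take $\delta=0$, and then $m^+=m+2$ and $H^3=2m+2$. These are Nos. 2, 4, 6.

**2.) $j=2$, $j^+=1$.** Then $M+2M^+=\alpha H$, with $\alpha$ odd because $M$ is primitive. We obtain
$$\alpha H^3=m+2m^+\le30,\qquad 8\delta^+=\alpha^2H^3-2\alpha m+2\delta.$$
If $\alpha>1$, the first relation forces $\alpha=3$, $H^3=10$ and $m=12$. The second then reads $8\delta^+=20$, which is impossible.

So $\alpha=1$ and $H^3=2m-2\delta+8\delta^+$. This gives
$$(m,m^+,H^3)=(8,4,16),\ (12,5,22),\ (8,8,24),\ (12,9,30).$$
These are Nos. 10, 12, 13, 14.

**3.) $j=j^+=2$.** Then $M\equiv H\equiv M^+$ modulo $2\operatorname{Pic}X$. So $M+M^+=\alpha H$ with $\alpha$ even. From $\alpha H^3\le24$ we get $\alpha=2$, and therefore
$$2\delta^+=4H^3-4m+2\delta.$$
This forces $H^3=m=12$ and $\delta=1$. But $H\equiv M$ modulo $2$ implies $H_S^2\equiv M_S^2=2$ modulo $4$, a contradiction. ∎

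**6.4. Proposition.** *If $\deg E=1$, then $X$ is of type $8$ in Table A.1.*

*Proof.* Write $jE=\alpha H-\beta M$ with positive integers $\alpha,\beta$. The equations $\deg E=1$ and $E_S^2=-2$ become
$$\alpha H^3=\beta m+j,\qquad \alpha(\beta m-j)=2j^2+2\delta\beta^2.$$

**1.) $\delta=0$.** The second equation reads $\alpha(\beta m-1)=2$ with $m\ge4$, or $\alpha(8\beta-2)=8$. Neither has a solution.

**2.) $\delta=1$, $j=1$.** Since $H^3$ is even, $m$ is odd, so $m\in\{7,9\}$. The number $\beta m-1$ divides $2\beta^2+2$, and hence also $2m^2+2\in\{100,164\}$. The only solution is $m=7$, $\beta=3$, $\alpha=1$. Then
$$H^2\cdot E=1,\qquad H\cdot M\cdot E=1,\qquad M^2\cdot E=2,$$
which contradicts the Hodge index theorem on $E$.

**3.) $\delta=1$, $j=2$.** Here $\alpha(6\beta-1)=\beta^2+4$, so $6\beta-1$ divides $145$. Thus $\alpha=1$ and $\beta\in\{1,5\}$. For $\beta=1$ we get $H^3=14$, which is No. 8.

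For $\beta=5$ we get $H^3=62$. Put $\mathcal F=\phi_*\mathcal O(E)$, with Chern classes $c_1,c_2$. From $H=2E+(3-c_1)M$ and $H^3=54+2(c_1^2-4c_2)$ we find $c_1=-2$ and $c_2=0$. The section of $\mathcal F$ given by the prime divisor $E$ has at most isolated zeros, hence none. So $\mathcal F=\mathcal O\oplus\mathcal O(-2)$, and $V$ is toric, contrary to our assumption. ∎

*Proof of Theorem 1.2.* Let $V$ be maximal and principal. If $V$ is toric, its anticanonical polytope lies in no larger reflexive polytope. By [KS98], every reflexive $3$-polytope is contained in one of $16$, so we are in case (1).

Assume that $V$ is not toric. By 3.7 and 4.5, some model $X$ is a Mori fibre space with $\rho(X)\le3$. If $H^3=8$, the curve section is a non-trigonal canonical curve of genus $5$, and we are in case (3). So let $H^3\ge10$.

If $\rho(X)=1$, then $V=X$ is factorial and terminal. It has a smoothing with the same Picard number, index and degree ([Na97], [JR11]). Iskovskikh's list [IP99], together with [Fj90] for index at least $3$, puts us in case (2) or (4).

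If $\rho(X)\ge2$, then 5.3, 6.3 and 6.4 put us in case (2) or (5). Here we use that a line bundle $\frac12H$ descends to $V$, by the base point free theorem. Existence is proved in Section 7. ∎

*Proof of Corollary 1.3.* By 1.1 we may assume that $V$ is maximal. Toric threefolds are rational. So are del Pezzo fibrations of degree at least $5$, $\mathbb P_1$-bundles over rational surfaces, and conic bundles over $\mathbb P_2$ with $\tau\le4$ (see [IP99]).

By [Pr19, Theorem 1.1], a factorial terminal Fano threefold of Picard number one and degree at least $10$ is rational, unless it is a quartic double solid, a smooth cubic, prime of genus $6$, or smooth and prime of genus $8$. Now apply 1.2. ∎

## 7. Existence

For all types except Nos. 7, 8, 9 and 11, Table A.1 gives references to examples. These examples have no fixed divisors, since their effective cones are spanned by the classes of their fibrations. Their anticanonical systems are free [JR06]. The implication (3)⇒(1) in 3.5 uses only freeness, so they are maximal.

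We construct the four remaining types directly. Small links between two conic bundles with non-empty discriminant, as in 7.2, were excluded in error in the first arXiv version of [JPR11].

**7.1. Proposition.** *Type $8$ is realized by a maximal Fano threefold.*

*Proof.* Let $Z\subset\mathbb P_2$ consist of six general points, and take a locally free extension
$$0\to\mathcal O\to\mathcal F\to\mathcal I_Z(2)\to0.$$
On $X=\mathbb P(\mathcal F)$ the given section defines a divisor $E\simeq\operatorname{Bl}_Z\mathbb P_2$, and $H=2E+M$. In the usual notation,
$$E|_E=2h-\sum e_i,\qquad H|_E=5h-2\sum e_i.$$
The second class is nef, so $H$ is nef. We find $\deg E=1$, $E_S^2=-2$ and $H^3=14$.

The only fixed divisor is $E$, and $(H+nE)_S\cdot E_S<0$ for $n\ge1$. Again $|H|$ is free by [JR06]. As in the proof of 3.5, the anticanonical model is maximal. ∎

**7.2. Proposition.** *Types $7$, $9$ and $11$ are realized by maximal Fano threefolds.*

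*Proof.* Let $n\in\{1,2,3\}$. Let $W\subset\mathbb P_2\times\mathbb P_2$ be a general divisor of bidegree $(2,2)$ containing the quadric surfaces
$$Q_i=\{x_i=y_i=0\},\qquad 1\le i\le n.$$
Their union is the base locus of this monomial linear system.

Write the equation of $W$ as $x_iA_i+y_iB_i$. On $Q_i$, the forms $A_i$ and $B_i$ define smooth irreducible curves of bidegrees $(1,2)$ and $(2,1)$. So $W$ has finitely many singular points, and at each of them the quadratic part of the equation has rank at least two. Hence $W$ is terminal. As a quadric section of the Segre variety it is principal, of degree $12$.

Apply [RS06] to the toric fourfold defined by the Newton polytope of $W$. This shows that the intersection of $W$ with the torus has trivial class group. Each coordinate section of $W$ is irreducible, or is the union of some $Q_i$ and one irreducible surface. So $\operatorname{Cl}W$ is generated by the $Q_i$ and the two hyperplane classes $M,M^+$.

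Unproject $Q_1$ by 3.2. Since $W$ is terminal, $Z=Q_1$. No other prime divisor $G$ is contracted, because $H'^2\cdot G\ge H^2\cdot G>0$. So the result is again terminal, its degree has increased by two, and the rank of its class group has dropped by one.

The $Q_i$ cut disjoint conics on $S$, so the remaining ones keep degree two and we can continue. After $n$ steps we reach a Fano threefold $V$ of degree $12+2n$ with $\rho(X)\le2$.

The general conics of the two projections of $W$ miss the $Q_i$ and all curves contracted or flopped along the way. So $M$ and $M^+$ define two different conic bundles on models of $V$. Both have degree $6+n$, so $\tau=\tau^+=6-n$. There are no fixed divisors, and $V$ is maximal by 3.5. ∎

## Appendix A. Tables

**A.1. Mori fibre spaces.** In Nos. 1–14 we have $\rho(X)=2$, and the notation is that of 6.1. The column "second ray" describes the other extremal ray of the effective cone. In the rows marked $*$, the second fibration may be replaced by a divisor which $\psi$ contracts to a curve. In No. 15 we have $\rho(X)=3$.

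| No. | $(-K_X)^3$ | fibration | second ray | $-K_X$ | example |
|---|---|---|---|---|---|
| 1* | 10 | $D_5$ | $D_5$ | $M+M^+$ | [Ta09] |
| 2 | 10 | $D_4$ | $C_6$ | $M+M^+$ | [JPR11], [Ta09] |
| 3* | 12 | $D_6$ | $D_6$ | $M+M^+$ | [Fk17] |
| 4 | 12 | $D_5$ | $C_5$ | $M+M^+$ | [Ta09] |
| 5* | 12 | $C_6$ | $C_6$ | $M+M^+$ | Mori–Mukai 2-6 |
| 6 | 14 | $D_6$ | $C_4$ | $M+M^+$ | [Fk17] |
| 7* | 14 | $C_5$ | $C_5$ | $M+M^+$ | 7.2 |
| 8 | 14 | $C_0$ | a plane $E$ | $M+2E$ | 7.1 |
| 9* | 16 | $C_4$ | $C_4$ | $M+M^+$ | 7.2 |
| 10 | 16 | $D_8$ | $D_4$ | $M+2M^+$ | [JPR11], [Ta09] |
| 11* | 18 | $C_3$ | $C_3$ | $M+M^+$ | 7.2 |
| 12 | 22 | $C_0$ | $D_5$ | $M+2M^+$ | [Ta09] |
| 13 | 24 | $D_8$ | $C_4$ | $M+2M^+$ | Mori–Mukai 2-18 |
| 14 | 30 | $C_0$ | $C_3$ | $M+2M^+$ | Mori–Mukai 2-24 |
| 15 | 12 | conic bundle over $B=\mathbb F_0$ or $\mathbb F_2$ with $\Delta\sim-2K_B$ | – | – | Mori–Mukai 3-1 |

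**A.2. Toric threefolds.** By [KS98, Table 1], the $16$ maximal reflexive polytopes are the anticanonical Newton polytopes of the following spaces:

- $\mathbb P_3$ and its quotient by $\operatorname{diag}(1,1,-1,-1)$;
- $\mathbb P(1,1,a,b)$ for $(a,b)=(1,2),(1,3),(2,2),(2,3),(2,4),(3,4),(3,5),(4,6)$;
- $\mathbb P_1\times\mathbb P_2$, $\mathbb P_1\times\mathbb P(1,1,2)$ and $\mathbb P_1\times\mathbb P_1\times\mathbb P_1$;
- three further bundles over $\mathbb P_1$ with fibre $\mathbb P_2$ or $\mathbb P(1,1,2)$.

## References

[BCHM10] C. Birkar, P. Cascini, C. Hacon, J. McKernan: Existence of minimal models for varieties of log general type. J. Amer. Math. Soc. **23** (2010).

[BKM25] A. Bayer, A. Kuznetsov, E. Macrì: Mukai models of Fano varieties. arXiv:2501.16157.

[CPS05] I. Cheltsov, V. Przyjalkowski, C. Shramov: Hyperelliptic and trigonal Fano threefolds. Izv. Math. **69** (2005).

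[Cu88] S. D. Cutkosky: Elementary contractions of Gorenstein threefolds. Math. Ann. **280** (1988).

[Fj90] T. Fujita: Classification theories of polarized varieties. London Math. Soc. Lecture Note Ser. **155** (1990).

[Fk17] T. Fukuoka: On the existence of almost Fano threefolds with del Pezzo fibrations. Math. Nachr. **290** (2017).

[IP99] V. A. Iskovskikh, Yu. G. Prokhorov: Algebraic Geometry V: Fano varieties. Springer 1999.

[Is79] V. A. Iskovskikh: Minimal models of rational surfaces over arbitrary fields. Izv. Akad. Nauk SSSR Ser. Mat. **43** (1979).

[JP08] P. Jahnke, T. Peternell: Almost del Pezzo manifolds. Adv. Geom. **8** (2008).

[JPR05] P. Jahnke, T. Peternell, I. Radloff: Threefolds with big and nef anticanonical bundles I. Math. Ann. **333** (2005).

[JPR11] P. Jahnke, T. Peternell, I. Radloff: Threefolds with big and nef anticanonical bundles II. Cent. Eur. J. Math. **9** (2011); arXiv:0710.2763.

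[JR06] P. Jahnke, I. Radloff: Gorenstein Fano threefolds with base points in the anticanonical system. Compos. Math. **142** (2006).

[JR11] P. Jahnke, I. Radloff: Terminal Fano threefolds and their smoothings. Math. Z. **269** (2011).

[Ka11] A.-S. Kaloghiros: The defect of Fano 3-folds. J. Algebraic Geom. **20** (2011).

[KMMT00] J. Kollár, Y. Miyaoka, S. Mori, H. Takagi: Boundedness of canonical $\mathbb Q$-Fano 3-folds. Proc. Japan Acad. Ser. A **76** (2000).

[Kr08] I. Karzhemanov: On Fano threefolds with canonical Gorenstein singularities. arXiv:0805.3927.

[KS98] M. Kreuzer, H. Skarke: Classification of reflexive polyhedra in three dimensions. Adv. Theor. Math. Phys. **2** (1998).

[Kw88] Y. Kawamata: Crepant blowing-up of 3-dimensional canonical singularities and its application to degenerations of surfaces. Ann. of Math. **127** (1988).

[MM83] S. Mori, S. Mukai: On Fano 3-folds with $B_2\ge2$. Adv. Stud. Pure Math. **1** (1983).

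[Mu02] S. Mukai: New developments in the theory of Fano threefolds: vector bundle method and moduli problems. Sugaku Expositions **15** (2002).

[Na97] Y. Namikawa: Smoothing Fano 3-folds. J. Algebraic Geom. **6** (1997).

[PR04] S. Papadakis, M. Reid: Kustin–Miller unprojection without complexes. J. Algebraic Geom. **13** (2004).

[Pr05] Yu. G. Prokhorov: On the degree of Fano threefolds with canonical Gorenstein singularities. Sb. Math. **196** (2005).

[Pr19] Yu. G. Prokhorov: Rationality of Fano threefolds with terminal Gorenstein singularities, I. arXiv:1907.05678.

[RS06] G. V. Ravindra, V. Srinivas: The Grothendieck–Lefschetz theorem for normal projective varieties. J. Algebraic Geom. **15** (2006).

[SD74] B. Saint-Donat: Projective models of K3 surfaces. Amer. J. Math. **96** (1974).

[Ta09] K. Takeuchi: Weak Fano threefolds with del Pezzo fibration. arXiv:0910.2188.
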